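\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bLambda}{\boldsymbol{\Lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\res}{res}

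\title{Non-contractible loops of Legendrians with trivial monodromy\\ from families of $2$-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the twisted theta invariant, a configuration space integral for diffeomorphisms of $4$-manifolds, obstructs contact isotopy in unit cotangent bundles. For every $2$-knot in $\R^4$, this gives a free abelian group of infinite rank of Legendrian loops based at its unit conormal bundle, all with trivial monodromy on the category of sheaves. It also shows that infinitely many knotted $3$-spheres in $S^1\times S^3$ have pairwise non-isotopic Legendrian conormal spheres, although these are smoothly isotopic and have equivalent sheaf categories.
\end{abstract}

\section{Introduction}

\noindent\textbf{Background.}
The unit conormal bundle $\Lambda_K$ of a closed submanifold $K\subset M$ is Legendrian in the unit cotangent bundle $U^*M$. How much of the topology of the space of submanifolds survives the passage from $K$ to $\Lambda_K$? For knots in $\R^3$, Shende \cite{Sh} and Ekholm--Ng--Shende \cite{ENS} showed that $\Lambda_K$ determines $K$ up to mirror image. Okamoto--Poppr \cite{OP} raised the corresponding question for the homotopy groups of spaces of submanifolds of $\R^n$. For $n=3$ they computed how a loop of knots acts on Legendrian contact homology in degree $0$. In this way they found loops of conormal tori which contract smoothly but not through Legendrians.

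Their tool, like that of \cite{Kal,SS,CG,CN}, is monodromy: a loop acts on an algebra or a category attached to the Legendrian. The category of sheaves microsupported in $\Lambda_K$ depends only on the stratified homotopy type of $(M,K)$, and in dimension four this is a serious limitation. Budney--Gabai \cite{BG} discovered that the group of loops of the unknotted $2$-sphere in $S^4$ is not finitely generated, and that $S^1\times S^3$ contains knotted non-separating $3$-spheres. Watanabe \cite{Wa} constructed diffeomorphisms of the same kind by surgery on theta graphs. The diffeomorphisms involved are homotopic, and even pseudo-isotopic, to the identity. We prove that contact topology detects Watanabe's diffeomorphisms nevertheless.

\medskip
\noindent\textbf{Main results.}
Write $\hat\phi$ for the contactomorphism of $U^*M$ induced by a diffeomorphism $\phi$ of $M$. Let $K\subset\R^4\subset S^4$ be a $2$-knot, that is, a smoothly embedded $2$-sphere. To a compactly supported diffeomorphism $\phi$ of $S^4\setminus K$ we attach a function $\Theta_\phi(s,t)$ of generic $(s,t)\in(\C^*)^2$, which is additive in $\phi$. It is a version of the invariant of \cite{Wa} with rank one local coefficients.

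\begin{theorem}\label{thm-1}
Let $K$ be a $2$-knot and $\phi$ a compactly supported diffeomorphism of $\R^4\setminus K$. If $\hat\phi$ is isotopic to the identity by a compactly supported contact isotopy of $U^*\R^4\setminus\Lambda_K$, then $\Theta_\phi=0$.
\end{theorem}

As in \cite{OP}, let $\pi_{\mathrm{Leg}}(\Lambda)$ be the fundamental group at $\Lambda$ of the space of unparametrized Legendrian submanifolds. Let $\bLambda(\gamma)\in\pi_{\mathrm{Leg}}(\Lambda_K)$ be the class of the conormals of a loop $\gamma$ based at $K$.

\begin{theorem}\label{thm-2}
For every $2$-knot $K\subset\R^4$ there are commuting loops $\gamma_3,\gamma_4,\dots$ of $2$-knots based at $K$ and an integer $k_0\geq3$, equal to $3$ for the unknot, with the following properties.
\begin{itemize}
\item[(i)] The classes $\bLambda(\gamma_k)$ for $k\geq k_0$ form a basis of a free abelian subgroup of $\pi_{\mathrm{Leg}}(\Lambda_K)$.
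\item[(ii)] Their monodromy on the category of sheaves on $\R^4$ microsupported in $\Lambda_K$, with any coefficients, is isomorphic to the identity.
\item[(iii)] A subgroup of finite corank in the group of (i) consists of loops which are contractible as loops of smooth submanifolds of $U^*\R^4$.
\end{itemize}
\end{theorem}

The method also distinguishes individual Legendrians. Let $\Sigma=\{1\}\times S^3\subset S^1\times S^3$, and let $\Lambda^+$ be one of the two components of $\Lambda_\Sigma$.

\begin{theorem}\label{thm-3}
There is a free abelian subgroup of infinite rank in $\pi_0\Diff(S^1\times S^3)$, consisting of classes $\theta$ homotopic to the identity, such that the conormal spheres $\hat\theta(\Lambda^+)$ of the spheres $\theta(\Sigma)$ are smoothly isotopic but pairwise not Legendrian isotopic. In particular, this group injects into the contact mapping class group of $U^*(S^1\times S^3)$.
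\end{theorem}

Here $\theta_*$ is an equivalence between the sheaf categories of $\Lambda^+$ and $\hat\theta(\Lambda^+)$ which is the identity on local systems, just as if the two spheres were Legendrian isotopic.

The idea is to use sheaves on $M\times M$. By Guillermou--Kashiwara--Schapira \cite{GKS}, a contact isotopy is quantized by an invertible kernel on $M\times M$. Conjugation by this kernel fixes the constant sheaf on the diagonal, and it fixes external products of sheaves whose microsupports are not moved. A suitable cone of a map between such objects is a local system on the configuration space of two points. So a contact isotopy, although it does not act on that space, acts on these local systems. We express $\Theta$ as a Massey product among them. For $2$-knots the product is relative to a neighborhood of $K$, over which the isotopy is trivial only in directions close to $\Lambda_K$. A microlocal cut-off deals with this point.

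\begin{remark}
We do not show that $\bLambda$ is injective on all loops of $2$-knots, and we do not decide whether $\Lambda_K$ determines the $2$-knot $K$.
\end{remark}

\noindent\textbf{Relation to earlier work.}
The smooth topology used here is due to others. The twisted theta invariant goes back to Kontsevich, March\'e and Lescop \cite{Les}, and in dimension four to Watanabe \cite{Wa}. Our diffeomorphisms follow his construction of $\Theta(1,t,t^k)$, and we evaluate the invariant by the method of Kuperberg--Thurston \cite{KT}. We include that computation because our coefficients and boundary conditions differ from those of \cite{Wa}. Massey products in two-point configuration spaces were used by Longoni--Salvatore \cite{LS}. Configuration spaces are related to string topology in \cite{NW} and to Floer theory in \cite{HKTY}. The maps \eqref{eq-trace} are the trace kernels of Kashiwara--Schapira \cite{KS2}. Legendrian invariants of a different kind, coming from torsion and pseudo-isotopy theory, are studied in \cite{AI,AIS}. What is new here is the contact invariance of $\Theta$ and its consequences.

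\medskip
\noindent\textbf{Organization of paper.}
Section \ref{sec-theta} defines $\Theta$. Section \ref{sec-sheaf} interprets it through sheaves and proves Theorem \ref{thm-1}. Section \ref{sec-graph} constructs the diffeomorphisms and computes their invariants. Section \ref{sec-app} proves Theorems \ref{thm-2} and \ref{thm-3}.

\medskip
\noindent\textbf{Notations.}
Coefficients are complex except in Section \ref{subsec-spheres}. We write $\Sh(Z)$ for the stable $\infty$-category of bounded complexes of sheaves on $Z$. All functors are derived, and $\circ$ denotes composition of kernels. A condition imposed on a differential form over a closed set is meant to hold near that set. The only exception is its boundary value, which is its pullback to the boundary.

\section{The theta invariant}\label{sec-theta}

\subsection{Configuration spaces of mapping tori}

We treat two cases together.
\begin{itemize}
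\item[(K)] $M=S^4$, and $X$ is the complement of a closed tubular neighborhood of a $2$-knot $K$. We put $Y=\partial\bar X\cong S^1\times S^2$, and $N\cong Y\times[-1,0)$ is a collar of the end of $X$.
\item[(C)] $M=X=S^1\times S^3$ and $N=\emptyset$.
\end{itemize}
In both cases $H_1(X;\Z)=\Z$. Let $L_t$ be the rank one local system with monodromy $t\in\C^*$. Call $t$ \emph{generic} if $L_t$ and $L_t^{-1}$ are acyclic on $X$. This excludes $t=1$ and at most finitely many other values \cite{Mil}. Call a pair $(s,t)$ generic if $s,t,st,t^2,st^2$ are generic.

Let $C(X)$ be the real oriented blow-up of $X\times X$ along the diagonal. Its interior is the configuration space of two points, and its boundary is the tangent sphere bundle. For $A\subset X$, let $C(A)$ be the preimage of $A\times A$. Put $\cL_t=L_t\boxtimes L_t^{-1}$. This local system is canonically trivial on $\partial C(X)$, and $\cL_s\otimes\cL_t=\cL_{st}$.

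Let $\phi$ be an orientation-preserving diffeomorphism of $X$ which is the identity near $N$ and on $H_1(X)$. Let $E_\phi$ and $C(E_\phi)$ be the mapping tori of $\phi$ on $X$ and on $C(X)$. Form the homotopy pushouts
\[
X_\phi=E_\phi\cup_{S^1\times N}N,\qquad C_\phi=C(E_\phi)\cup_{S^1\times C(N)}C(N).
\]
The boundaries give an $S^3$-bundle $S_\phi\subset C_\phi$ over $X_\phi$. We extend $\cL_t$ to $C_\phi$ so that it is trivial on $S_\phi$. The \emph{residue} of a class on $C_\phi$ is the fiber integral of its restriction to $S_\phi$.

\begin{lemma}\label{lem-res}
For generic $t$, the residue $H^j(C_\phi;\cL_t)\to H^{j-3}(X_\phi)$ is an isomorphism.
\end{lemma}
\begin{proof}
The third term in the Gysin sequence of the diagonal is the cohomology of the fiberwise square with coefficients in $\cL_t$. It vanishes for each of $E_\phi$, $S^1\times N$ and $N$, since $L_t$ is acyclic on $X$ and on $N$. Now apply Mayer--Vietoris.
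\end{proof}

The \emph{propagator} is the class $\omega_t\in H^3(C_\phi;\cL_t)$ with residue $1$. We use the same name and symbol for its restriction to $C(X)$. We identify $H^8(C_\phi;\cL_t)\cong H^5(X_\phi)$ with $\C$ by integration.

\subsection{Definition as a Massey product}

Call $\phi$ \emph{balanced} if $\omega_t|_{S_\phi}$ is a class $\sigma$ independent of $t$.

In case (K) every $\phi$ is balanced. Indeed, $X$ is a homology circle and $H^j(X_\phi,X)=H^{j-1}(X,N)$ vanishes for $j\leq3$. So $H^3(X_\phi)=0$, and a class in $H^3(S_\phi)$ is determined by its fiber integral.

In case (C) the identity is balanced. Here $X$ is a Lie group, and $\omega_t$ is the pullback under $(x,y)\mapsto y^{-1}x$ of the class in $H^3(X\setminus\{1\};L_t)$ with value $1$ on a small sphere about $1$.

Let $\phi$ be balanced. By Lemma \ref{lem-res}, every class in $H^*(C_\phi;\cL_t)$ is $\omega_t$ times a class pulled back from $X_\phi$. Since $\sigma$ has odd degree, $\sigma^2=0$. Hence the product of a class with coefficients $\cL_s$ and one with coefficients $\cL_t$ has residue zero, and so vanishes when $s,t,st$ are generic. The following Massey product is therefore defined and has no indeterminacy.

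\begin{definition}
For balanced $\phi$ and generic $(s,t)$, put
\[
\Theta_\phi(s,t)=\langle\omega_s,\omega_t,\omega_t\rangle\in H^8(C_\phi;\cL_{st^2})=\C .
\]
\end{definition}

This depends only on the isotopy class of $\phi$ relative to $N$, and is unchanged when $N$ or the tubular neighborhood of $K$ shrinks. The balanced diffeomorphisms form a group, and
\begin{equation}\label{eq-add}
\Theta_{\phi\psi^{\pm1}}=\Theta_\phi\pm\Theta_\psi .
\end{equation}
To see this, apply the discussion above to the family over the figure eight with monodromies $\phi$ and $\psi$. It is balanced, its group $H^8$ is $\C^2$, and Massey products are natural under maps from the circle to the figure eight.

\subsection{An integral formula}

Let $N'\subset\operatorname{int}N$ be a smaller collar of the end. Call a form on $C(E_\phi)$ \emph{admissible} if it is pulled back from $C(N)$ over $S^1\times C(N)$, and vanishes at the pairs with one point in $N'$ and the other outside $\operatorname{int}N$. Forms with the first property compute the cohomology of $C_\phi$. For generic $t$ the second property does not change the cohomology with coefficients in $\cL_t$, because $L_t^{\pm1}$ is acyclic on $N'$.

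A \emph{normalized system} is a finite collection of closed admissible forms representing propagators $\omega_t$, all with the same boundary value. We use the same terms on a single fiber $C(X)$. Forms on the boundary extend, so $\phi$ is balanced if and only if there are normalized systems for all finite sets of generic parameters.

\begin{lemma}\label{lem-int}
For a generic pair $(s,t)$ and any normalized system $\omega_s,\omega_t,\omega_{1/st}$,
\[
\Theta_\phi(s,t)=\int_{C(E_\phi)}\omega_s\wedge\omega_t\wedge\omega_{1/st}.
\]
\end{lemma}
\begin{proof}
Choose an admissible $\alpha$ with $d\alpha=\omega_s\wedge\omega_t$. As $\omega_t\wedge\omega_t=0$, the Massey product is represented by $\alpha\wedge\omega_t$. Its integral over $\partial C(E_\phi)$ equals that of $\alpha\wedge\omega_{1/st}$. Apply Stokes' theorem. The end contributes nothing, since at pairs with a point in $N'$ all the forms either vanish or are pulled back from the $8$-dimensional space $C(N)$.
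\end{proof}

\section{Sheaves on $M\times M$ and contact isotopies}\label{sec-sheaf}

\subsection{Propagators as morphisms of kernels}\label{subsec-T}

Let $\cF_a\in\Sh(M)$ be $L_a$ on $\bar X$, extended by zero. Let $\cF'_a$ be $L_a^{-1}$ on $X$, extended by zero, so that $\cF'_a[4]$ is the Verdier dual of $\cF_a$. Put $P_a=\cF_a\boxtimes\cF'_a$ and $I=\C_\Delta$, where $\Delta\subset M\times M$ is the diagonal. Let $\cC\subset\Sh(M\times M)$ be the stable subcategory generated by $I$ and all the $P_a$.

Both $\Hom^*(I[-4],P_a)$ and $\Hom^*(P_a,I)$ equal $\Hom^*(\cF_a,\cF_a)=H^*(X)$; see \cite[\S3.4]{KS}. The identity of $\cF_a$ gives
\begin{equation}\label{eq-trace}
I[-4]\xrightarrow{\ e_a\ }P_a\xrightarrow{\ \epsilon_a\ }I .
\end{equation}
Put $T_a=\Cone(e_a)$. Over $X\times X$ the map $e_a$ is the Thom class of the diagonal. So there $T_a$ is the direct image of $\cL_a$ from the complement of $\Delta$, and the connecting map $T_a\to I[-3]$ is the residue. If $b/a$ is generic, then $\Hom^*(P_a,P_b)=0$ by the K\"unneth formula.

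\begin{lemma}\label{lem-T}
In case (K), let $a$ and $b/a$ be generic. Then $\Hom^j(T_a,T_b)=0$ for $j\geq5$, and some $w_{ab}\in\Hom^3(T_a,T_b)$ restricts to $\omega_{b/a}$ on $X\times X\setminus\Delta$.
\end{lemma}
\begin{proof}
We have $\Hom^j(P_a,T_b)=\Hom^{j-3}(P_a,I)=H^{j-3}(X)$, which lives in degrees $3$ and $4$. The complex $\Hom(I[-4],T_b)$ is the cone of the restriction of cochains from $M$ to $X$. Its cohomology is $H^1(X)$ in degree $1$ and $H^4(M)$ in degree $3$. The first claim follows from the exact sequence
\[
\Hom^{j-1}(I[-4],T_b)\to\Hom^j(T_a,T_b)\to\Hom^j(P_a,T_b)\to\Hom^j(I[-4],T_b).
\]
For $j=3$, the element of the third group given by $\epsilon_a$ restricts to the propagator, up to sign. Its image in the last group is $\epsilon_ae_a\in H^4(M)$. Multiplication by this class on $H^*(M)=H^*(M\times M;I)$ factors through $H^*(M\times M;P_a)=0$. So the class vanishes, and the element lifts.
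\end{proof}

\subsection{Quantization of contact isotopies}

We regard a contact isotopy $(\Phi_u)_{u\in[0,1]}$ of $U^*M$ with $\Phi_0=\mathrm{id}$ as a homogeneous Hamiltonian isotopy of $T^*M\setminus0$, with homogeneous Hamiltonian $h_u$.

\begin{theorem}[{\cite[\S3]{GKS}}]\label{thm-GKS}
Let $M$ be closed. There is $\cK\in\Sh(M\times M\times[0,1])$ with $\cK_0=\C_\Delta$, whose microsupport off the zero section consists of the covectors $(\Phi_u(p),-p,-h_u(\Phi_u(p))\,du)$. It is invertible for composition relative to $[0,1]$, and its inverse is the kernel of $(\Phi_u^{-1})$. In particular $\cK_u\circ(-)$ is an equivalence which moves microsupports by $\Phi_u$. The same holds over any commutative ring of finite global dimension.
\end{theorem}

Pullback from $Z$ to $Z\times[0,1]$ is fully faithful, and its image consists of the sheaves whose microsupport has no $du$-component \cite[Proposition 5.4.5]{KS}. We call these \emph{constant in $u$}. Suppose that $\Omega=-\Omega$ is a conic set near which the isotopy is the identity, so that $h_u=0$ on $\Omega$. The estimates for tensor products and proper direct images \cite[\S5.4]{KS} give the following.
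\begin{itemize}
\item[($*$)] If every covector in the microsupport of $\cG\in\Sh(Z\times M)$ has its $M$-component in $\Omega\cup0$, then $\cG\circ\cK^{\pm1}$ is constant in $u$. The same holds for composition on the other side.
\end{itemize}

Assume that $\Omega\cup0$ contains the microsupports of all $\cF_a$ and $\cF'_a$. In case (C) we may take $\Omega=\emptyset$. Then $\cK\circ G\circ\cK^{-1}$ is constant in $u$ for $G=P_a$ by ($*$), and for $G=I$ by invertibility. Hence it is constant for every $G\in\cC$. Comparing $u=0$ with $u=1$, we obtain an isomorphism of exact functors on $\cC$,
\begin{equation}\label{eq-zeta}
\zeta_G\colon G\xrightarrow{\ \sim\ }\cK_1\circ G\circ\cK_1^{-1}.
\end{equation}

\subsection{A cut-off near the knot}\label{subsec-cut}

We now work in case (K). The kernels below are adapted from the microlocal cut-off of \cite[\S5.2]{KS}.

Choose a bicollar $U=Y\times(-3,3)$ of $Y$, with coordinate $r$ negative on $X$, and extend $L_a$ over $U$. Fix a Riemannian metric on $Y$. For $x,z\in U$, let $d(x,z)$ be the distance between their $Y$-components. For $c>0$ with $c\operatorname{diam}Y\leq1$, put
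\[
\Omega=\{\eta+\rho\,dr\in T^*U\mid\eta\in T^*Y,\ \rho\neq0,\ |\eta|\leq c|\rho|\}.
\]
Let $U'=Y\times(-\delta,\delta)$, where $0<\delta<1$ and $2\delta/c$ is less than the injectivity radius of $Y$. Let $W_1\in\Sh(U'\times M)$ and $W_2\in\Sh(M\times U')$ be the constant sheaves on the locally closed sets
\[
\{(x,z)\mid r(x)+c\,d(x,z)\leq r(z)<2\},\qquad
\{(z,x')\mid -2<r(z)\leq r(x')-c\,d(z,x')\}.
\]
Each set is bounded by two disjoint graphs over which $r(z)$ is a $c$-Lipschitz function of the $Y$-component of $z$. So the $M$-components of the microsupports of $W_1$ and $W_2$ lie in $\Omega\cup0$. Both sets are connected, so the space of automorphisms of $W_i$ is the discrete group $\C^*$.

Let $\res$ denote restriction to $U'\times U'$, and put $m(G)=W_1\circ G\circ W_2$. Both sets above contain the diagonal of $U'$ as a closed subset. This gives a natural transformation $\kappa\colon m\to\res$.

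\begin{lemma}\label{lem-cut}
$\Hom^*(\Cone\kappa_G,\res G')=0$ for all $G,G'\in\cC$.
\end{lemma}
\begin{proof}
It suffices to treat the generators.

Let $G=P_a$. The stalk of $W_1\circ\cF_a$ at $x$ is the cohomology of $L_a$ on $\{z\mid r(x)+c\,d(x,z)\leq r(z)\leq0\}$. This set is empty if $r(x)>0$, and is a compact cone with vertex $x$ otherwise. So $W_1\circ\cF_a\to\cF_a|_{U'}$ is an isomorphism. On the other side, use the triangle
\[
\cF'_a\to L_a^{-1}\to(L_a^{-1})_{\{r\geq0\}}
\]
on $U$. The last term is unchanged by $(-)\circ W_2$, for the reason just given. The middle term is sent to zero, since half-open intervals have no compactly supported cohomology. Hence $\Cone\kappa_{P_a}=\cF_a\boxtimes L_a^{-1}$ on $U'\times U'$. Its morphisms to $I$ form $H^*(U',\{r>0\})=0$. Its morphisms to $P_b$ have the K\"unneth factor $H^*(U',\{r\geq0\};L_{a/b})=0$.

Let $G=I$. The stalk of $W_1\circ W_2$ at $(x,x')$ is the cohomology of the compact set
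\[
\{z\mid r(x)+c\,d(x,z)\leq r(z)\leq r(x')-c\,d(z,x')\}.
\]
This set is non-empty exactly when $(x,x')$ lies in $J=\{r(x')-r(x)\geq c\,d(x,x')\}$. It then projects with interval fibers onto a subset of $Y$ which is geodesically star-shaped about $x$, so it is contractible. Thus $m(I)=\C_J$ and $\Cone\kappa_I=\C_{J\setminus\Delta}[1]$. This sheaf vanishes on $\Delta$, so it has no morphisms to $I$. By duality, its morphisms to $P_b[4]$ are those from $\C_{J\setminus\Delta}[1]\circ\cF_b$ to $\cF_b$ on $U'$. They vanish, because $\C_J\circ\cF_b\to\cF_b$ is an isomorphism by the computation for $W_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-1}}

Extend the contact isotopy by the identity to $U^*S^4$. It is the identity near $\Lambda_K$ and over a neighborhood of $\infty$. Choose a thin tubular neighborhood of $K$, and a thin bicollar $U$ on which $r$ is a function of the distance to $K$. Then $\phi$ is the identity on $U$ and on $M\setminus X$, and the directions $\pm dr$ are close to $\Lambda_K$. For small $c$, the isotopy is therefore the identity near the set $\Omega$ of Section \ref{subsec-cut}. Take $N\subset U'$.

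\medskip\noindent\emph{Step 1: $\cK_1$ is the constant sheaf $\C_\Gamma$ on the graph of $\phi$.}
The kernel $\C_\Gamma^{-1}\circ\cK_1$ is microsupported in the union of the zero section and the conormal of $\Delta$. So it is locally constant on $\Delta$ and on its complement. It equals $\C_\Delta$ near $\{\infty\}\times M$, where $\cK$ is constant in $u$. The complement of $\Delta$ is connected and $\Delta$ is simply connected, so the kernel is $\C_\Delta$.

Write $\phi_*$ for direct image under $\phi\times\phi$. Then \eqref{eq-zeta} is an isomorphism $\zeta\colon\mathrm{id}\to\phi_*$ on $\cC$. Since $\phi$ is the identity on $U$, we have tautological identifications $\res\phi_*=\res$ and $m\phi_*=m$, compatible with $\kappa$. So $\res(\zeta)$ and $m(\zeta)$ are automorphisms of the functors $\res$ and $m$ on $\cC$.

\medskip\noindent\emph{Step 2: after multiplying $\zeta$ by a scalar, $\res(\zeta)$ is homotopic to the identity.}
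We have
\[
m(\cK\circ G\circ\cK^{-1})=(W_1\circ\cK)\circ G\circ(\cK^{-1}\circ W_2),
\]
and the two outer factors are constant in $u$ by ($*$). A trivialization in the $u$-direction is determined by its value at $u=0$. Hence $m(\zeta)$ is induced by isomorphisms $W_1\cong W_1\circ\C_\Gamma=W_1$ and $W_2\cong\C_\Gamma^{-1}\circ W_2=W_2$. These are scalars, so after rescaling $\zeta$ we have $m(\zeta)\simeq\mathrm{id}$. By naturality,
\[
\res(\zeta)\,\kappa\simeq\kappa\,m(\zeta)\simeq\kappa .
\]
By Lemma \ref{lem-cut}, precomposition with $\kappa$ is an equivalence from the space of natural transformations $\res\to\res$ on $\cC$ to the space of natural transformations $m\to\res$. So $\res(\zeta)\simeq\mathrm{id}$.

\medskip\noindent\emph{Step 3: the Massey product vanishes.}
Objects of $\cC$ are locally constant on $X\times X\setminus\Delta$. A locally constant complex on $C_\phi$ is the same as one on $C(X)$, together with an isomorphism to its image under $\phi_*$ and a homotopy from that isomorphism to the identity over $C(N)$. So Step 2 provides an exact functor $R$ from $\cC$ to locally constant complexes on $C_\phi$, which lifts the restriction to $C(X)$.

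Since $\pi_1C(X)\to\pi_1C_\phi$ is onto, $R(T_a)=\cL_a$. Let $(s,t)$ be generic. Choose $a$ so that $a,as,ast,ast^2$ are generic, and take the morphisms of degree $3$ from Lemma \ref{lem-T}:
\[
T_a\longrightarrow T_{as}\longrightarrow T_{ast}\longrightarrow T_{ast^2}.
\]
Their images under $R$ have residue $1$, so they are $\omega_s,\omega_t,\omega_t$. In $\cC$, the two consecutive compositions have degree $6$ and the Toda bracket has degree $8$. All of these vanish by Lemma \ref{lem-T}. Exact functors preserve Toda brackets, and in the target of $R$ these are the Massey products, up to sign. Therefore $\Theta_\phi(s,t)=0$. \qed

\section{Diffeomorphisms from theta graphs}\label{sec-graph}

\subsection{Two Borromean modifications}

Let $V$ be a compact $4$-manifold and $j\in\{0,1\}$. A \emph{modification} of $V$ is a family of manifolds $\tilde V\to S^j$, with fiber $V$ over the base point and with boundary $S^j\times\partial V$. Let $\hat V$ be the result of collapsing this boundary onto $\partial V$. The modification is \emph{homologically trivial} if $S^j\times z$ bounds in $\tilde V$ whenever the cycle $z\subset\partial V$ bounds in $V$. Equivalently, $H^*(\hat V)\to H^*(V)$ is onto. We use two examples.

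\medskip\noindent(I)
Let $V_1$ be the exterior in $D^4$ of a trivial tangle with two $2$-discs $D_1,D_2$ and an arc $\alpha$. It is a regular neighborhood of the wedge of the three meridians. Let $x_1,x_2,x_3\in H^*(V_1)$ be the dual classes, of degrees $1,1,2$. Let $\alpha'$ be an arc which differs from $\alpha$ by the commutator of the meridians of $D_1$ and $D_2$, and let $V_1'$ be the exterior of $D_1\cup D_2\cup\alpha'$. A framing of $\alpha'$ identifies $\partial V_1'$ with $\partial V_1$. This is a modification over $S^0$. It is homologically trivial because the linking numbers remain zero.

\medskip\noindent(II)
Let $V_2$ be the exterior in $D^4$ of a trivial tangle with two arcs $\alpha_1,\alpha_2$ and a $2$-disc $D_3$. Let $y_1,y_2,y_3$ be the classes dual to the meridians, of degrees $2,2,1$. Push a finger of $\alpha_1$ along a path winding once around $D_3$, swing it around the meridian sphere of $\alpha_2$, and retract it. Then perform the reverse motion along a direct path.

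This loop of arcs is contractible once $D_3$ is forgotten, and we frame it using the contraction. Isotopy extension gives a diffeomorphism $\psi$ of $V_2$ which is the identity near the boundary. It is isotopic to the identity, relative to the boundary, in the exterior of $\alpha_1\cup\alpha_2$. That exterior has the same $H_2$ as $V_2$, so the variation $H_2(V_2,\partial V_2)\to H_2(V_2)$ of $\psi$ is zero. In the other degrees its source or target is zero. Hence the mapping torus $\tilde V_2$ of $\psi$ is a homologically trivial modification over $S^1$.

\medskip
The manifolds $V_1,V_1',V_2$ have no cohomology relative to the boundary in degrees less than $2$. So $H^i(\hat V_1)=H^i(V_1)$ for $i\leq1$, and $H^i(\hat V_2)=H^i(V_2)$ for $i\leq2$.

\begin{lemma}\label{lem-triple}
In $\hat V_1$, the class $x_1x_2$ is Poincar\'e dual to the meridian sphere of $\alpha$, up to sign. Moreover $\int_{\hat V_2}y_1y_2y_3=\pm1$.
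\end{lemma}
\begin{proof}
Choose disjoint balls $F_1,F_2$ spanning $D_1,D_2$. The arc $\alpha'$ crosses them in the order $F_1,F_2,F_1,F_2$, and meets each twice with opposite signs. The class $x_i$ is dual to the union of $F_i\subset V_1$ with the hypersurface in $V_1'$ obtained by tubing $F_i$ along the subarc between its two crossings. Make the tube of $F_1$ thicker than that of $F_2$. The two hypersurfaces then meet only where the thick tube crosses $F_2$, and this is one meridian sphere.

For the second claim, view $\tilde V_2$ as the exterior of the traces of the tangle in $S^1\times D^4$. Choose a disc $F$ spanning $\alpha_2$ and a disjoint ball $F'$ spanning $D_3$. The trace of $\alpha_1$ meets $S^1\times F$ in two points of opposite signs. It meets $S^1\times F'$ in a circle, which bounds a disc in the trace containing exactly one of the two points. Tube $S^1\times F$ along an arc which joins the two points and crosses the circle once. Tube $S^1\times F'$ more thinly along the disc. The resulting chains have product boundaries and are dual to $y_2$ and $y_3$. They meet in one meridian sphere of $\alpha_1$, on which $y_1$ has value $\pm1$.
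\end{proof}

\subsection{Extending normalized systems}

Let $X$ be as in (K) or (C), and let $V\subset X$ be a copy of $V_1$ or $V_2$. Put $W=X\setminus\operatorname{int}V$ and $\tilde X=(S^j\times W)\cup\tilde V$. Let $C(\tilde X)\to S^j$ be the fiberwise configuration space.

\begin{lemma}\label{lem-extend}
Suppose that $V$ lies in the interior of a ball $B\subset X\setminus N$. Then every normalized system on $C(X)$ extends to a normalized system on $C(\tilde X)$ which is pulled back from $C(W)$ over $S^j\times C(W)$.
\end{lemma}
\begin{proof}
We may change the given forms by differentials of admissible forms with boundary value zero, since such primitives extend in the required way. Trivialize the local systems over $B$. As $H^3(B\times B,\Delta)=0$, we may then assume that all forms of the system agree on $C(B)$.

Choose a slightly smaller ball $B'$ with $V\subset\operatorname{int}B'$. Choose a map $f\colon\tilde X\to X$ which is the identity on the base fiber, is the projection on $S^j\times W$, and sends $\tilde V$ into $\operatorname{int}B'$. Put $A_0=C(X)\cup(S^j\times C(W))$. Let $A$ be the union of $A_0$ with the pairs having one point in $\tilde V$ and the other outside $\operatorname{int}B'$. Then $(f\times f)^*\omega_t$ is a closed form on $A$. Pairs outside $A$ have both points in the modified ball $B'$, where these forms do not depend on $t$. So it suffices to extend one of them to a closed form, and to use the same extension for the others. We show that its class is the restriction of the propagator of $\tilde X$.

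The cohomology of $X\setminus\operatorname{int}B'$ with coefficients in $L_t^{\pm1}$ lies in degree $3$. So $H^3(A,A_0;\cL_t)=0$, and it suffices to compare the two classes on $A_0$. Their difference lies in the summand $H^{3-j}(C(W);\cL_t)$ of $H^3(A_0;\cL_t)$. It has residue zero, so it comes from $W\times W$. Since $L_t^{\pm1}$ is acyclic on $X$, Mayer--Vietoris shows that $H_*(W;L_t^{\pm1})$ is spanned by cycles of $\partial V$ which bound in $V$. Take two of them, $z$ and $z'$, and push $z'$ away from $V$. By homological triviality, $S^j\times z\times z'$ bounds in $C(\tilde X)$, so the propagator vanishes on it. The pulled back form vanishes on it too. Thus the difference is zero.
\end{proof}

\subsection{The diffeomorphisms $\theta_k$ and their invariants}\label{subsec-thetak}

Let $G$ be a thickened theta graph, consisting of two $4$-balls joined by three $1$-handles. Place $V_1\subset D^4$ in one ball and $V_2\subset D^4$ in the other. Move $V_1$ by an isotopy which, for $i=1,2,3$, pushes a finger of its $i$-th meridian through the $i$-th handle and once across the $i$-th meridian of $V_2$. Now $V_1$ and $V_2$ are disjoint, and each still lies in a ball in $G$.

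Replacing $V_1$ by $V_1'$ does not change the ball containing it, because both are tangle exteriors in $D^4$. So the resulting manifold is diffeomorphic to $G$ relative to the boundary. It contains $V_2$, and thus $\psi$ defines a diffeomorphism $\vartheta$ of $G$ which is the identity near $\partial G$.

Regard $S^1\times D^3$ as the exterior of a trivial $2$-disc in a $4$-ball $D$. Embed $G$ in a small ball in $S^1\times D^3$, and let $\vartheta_0$ be the resulting diffeomorphism. For $k\geq3$, isotope $G$ in $D$ by dragging its second handle once, and its third handle $k$ times, across the disc. Let $\vartheta_k$ be the diffeomorphism given by the new embedding, and put
\[
\theta_k=\vartheta_k\vartheta_0^{-1}\in\Diff_\partial(S^1\times D^3).
\]
The isotopy of $G$ also gives an isotopy of $D$, relative to the boundary, from the identity to $\theta_k$.

In case (K), we take $D\subset\R^4$ to be a ball meeting $K$ in the trivial disc. In case (C), we embed $S^1\times D^3$ in $S^1\times S^3$ in the standard way. Put
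\[
\Pi_k(t_1,t_2,t_3)=\det\begin{pmatrix}1&t_1&t_1^k\\1&t_2&t_2^k\\1&t_3&t_3^k\end{pmatrix}.
\]

\begin{proposition}\label{prop-value}
In both cases $\theta_k$ is balanced, and
\[
\Theta_{\theta_k}(s,t)=\pm\bigl(\Pi_k(s,t,s^{-1}t^{-1})+\Pi_k(s^{-1},t^{-1},st)\bigr).
\]
As a Laurent polynomial in $s$, it has leading term $\pm(t^{k-1}-t)s^k$. In particular, the functions $\Theta_{\theta_k}$ for $k\geq3$ are linearly independent.
\end{proposition}
\begin{proof}
Embed $G$ in $X$ so that its handles have winding numbers $p_1,p_2,p_3$. Let $X'$ be $X$ with $V_1$ replaced by $V_1'$. Let $E$ and $E'$ be the mapping tori of $\psi$ on $X$ and on $X'$. Then $E'$ is the mapping torus of $\vartheta$. The family $E$ is trivial, because $\psi$ is isotopic to the identity in the ball containing $V_2$.

\emph{Choice of forms.} Take a normalized system on $C(X)$, and extend it to $C(X')$ and to $C(E)$ by Lemma \ref{lem-extend}. On $C(E')$, use the forms of $C(E)$ at pairs avoiding $\operatorname{int}V_1'$. Use the forms of $C(X')$ on the base fiber and at pairs avoiding $\operatorname{int}V_2$. These prescriptions agree on overlaps. It remains to extend over $V_1'\times\tilde V_2$ and over its image under the exchange of the two points. The obstruction lies in $H^3((V_1',\partial)\times(V_2,\partial))=0$. This region misses the diagonal, so we obtain a normalized system on $C(E')$. In particular $\vartheta$ is balanced.

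\emph{Reduction to a product.} Put $(t_1,t_2,t_3)=(s,t,s^{-1}t^{-1})$, and apply Lemma \ref{lem-int} to $E'$ and $E$. The two integrands agree at pairs avoiding $V_1$ and $V_1'$. Both vanish at pairs avoiding $V_2$, where they are pulled back from a fiber. The forms glue to give classes on $\hat V_1\times\hat V_2$, and we get
\begin{equation}\label{eq-KT}
\Theta_\vartheta(s,t)=\int_{\hat V_1\times\hat V_2}\omega_{t_1}\omega_{t_2}\omega_{t_3}+\int_{\hat V_2\times\hat V_1}\omega_{t_1}\omega_{t_2}\omega_{t_3}.
\end{equation}

\emph{Evaluation.} Trivialize the local systems over the two balls, and decompose $\omega_t\in H^3(\hat V_1\times\hat V_2)$ by the K\"unneth formula. Its component of bidegree $(0,3)$ vanishes, because the restriction to $V_1\times\hat V_2$ extends to $(X\setminus V_2)\times\hat V_2$, and $H^0(X\setminus V_2;L_t)=0$. The top bidegree $(4,5)$ can then be reached only as $(1,2)+(1,2)+(2,1)$.

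Each meridian of $V_1$ bounds in its ball. By Stokes' theorem, the value of $\omega_t$ on a product of two meridians is therefore their linking number weighted by holonomy. With a suitable choice of trivializations and of the generator of $H_1(X)$, this reads
\[
\omega_t|_{V_1\times V_2}=\pm t^{p_1}x_1y_1\pm t^{p_2}x_2y_2\pm t^{p_3}x_3y_3,
\]
with signs independent of $t$. This determines the $(1,2)$-component. It determines the $(2,1)$-component up to classes of $H^2(\hat V_1)$ vanishing on $V_1$, and these pair trivially with $x_1x_2$ by Lemma \ref{lem-triple}. The three classes $x_iy_i$ anticommute. So by Lemma \ref{lem-triple}, the first integral in \eqref{eq-KT} is $\pm\det(t_i^{p_l})_{i,l}$.

Since $\dim X$ is even, exchanging the two points preserves orientations and residues, and it takes the class $\omega_t$ to $\omega_{1/t}$. The second integral is thus obtained from the first by inverting all $t_i$.

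For $\vartheta_k$ we have $(p_1,p_2,p_3)=(0,1,k)$. For $\vartheta_0$ all $p_l$ are zero and the determinants vanish. The formula follows from \eqref{eq-add}, and the leading term is read off from the determinants.
\end{proof}

\section{Detecting loops and knotted Legendrian spheres}\label{sec-app}

\subsection{Proof of Theorem \ref{thm-2}}

Let $(\tau_u)_{u\in[0,1]}$ be an isotopy, supported in a tubular neighborhood of $K$, which rotates the normal planes by the angle $2\pi u$ near $K$. Put $\tau=\tau_1$.

\begin{lemma}\label{lem-loop}
Let $(F_u)$ be a compactly supported isotopy of $\R^4$ from the identity to a diffeomorphism $\phi$ which is the identity near $K$. If the loop $(\Lambda_{F_u(K)})$ is trivial in $\pi_{\mathrm{Leg}}(\Lambda_K)$, then $2\Theta_\phi\in\Z\,\Theta_\tau$.
\end{lemma}
\begin{proof}
By Legendrian isotopy extension, the path $(\hat F_u)$ is homotopic relative to its ends to a path $(\Phi_u)$ of compactly supported contactomorphisms preserving $\Lambda_K$. It restricts to a loop in $\Diff(\Lambda_K)$. Hatcher \cite{Hat} proved that $\Diff(S^1\times S^2)\simeq O(2)\times O(3)\times\Omega SO(3)$. So $\pi_1\Diff(\Lambda_K)=\Z\oplus\Z/2$, where $\Z$ is generated by the restriction of $(\hat\tau_u)$.

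For some $n$, the path $\hat\tau_u^{-n}\Phi_u^2$ therefore restricts to a contractible loop. By isotopy extension we deform it, relative to its ends, so that it fixes $\Lambda_K$ pointwise. The germs of coorientation-preserving contactomorphisms fixing a Legendrian pointwise form a contractible space. Indeed, in the $1$-jet space, conjugation by fiberwise scaling retracts it onto the convex set of multiplications by positive functions. So we may also arrange that the path is the identity near $\Lambda_K$. Theorem \ref{thm-1} now gives $\Theta_{\tau^{-n}\phi^2}=0$.
\end{proof}

Let $\gamma_k$ be the loop traced by $K$ under the isotopy of $D$ from the identity to $\theta_k$. These loops come from the space of framed long $2$-knots in $D$, which is an H-space. So they commute.

(i) By Proposition \ref{prop-value}, the $\gamma_k$ form a basis of a free abelian group on which $\Theta$ is injective. By Lemma \ref{lem-loop}, the kernel of $\bLambda$ on this group is cyclic. So it lies in the span of the $\gamma_k$ with $k<k_0$, for some $k_0$. If $K$ is unknotted, the rotation about $K$ extends to a circle action on $S^4$. Then $\tau$ is isotopic to the identity relative to a neighborhood of $K$, so $\Theta_\tau=0$ and the kernel is trivial.

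(ii) The monodromy is the direct image under $\theta_k$, acting on sheaves which are locally constant on $K$ and on its complement. The manifold $S^1\times D^3$ is a $K(\Z,1)$, and $H^1(S^1\times D^3,\partial;\Z)=0$. So $\theta_k$ is homotopic to the identity within $S^1\times D^3$, relative to the boundary. The pullback of a sheaf in our category along this homotopy is constant in the homotopy parameter. This gives a natural isomorphism from $\theta_k^*$ to the identity.

(iii) Since $\hat\theta_k$ is the identity near $\Lambda_K$, our group maps to $\pi_1\mathrm{Emb}$, where $\mathrm{Emb}$ is the space of smooth embeddings of $S^1\times S^2$ in the simply connected $7$-manifold $U^*\R^4$. Let $\mathrm{Imm}$ be the space of immersions. By the Smale--Hirsch theorem, $\pi_1\mathrm{Imm}$ is finitely generated and nilpotent. In these dimensions, Dax's theorem \cite{Dax} identifies $\pi_2(\mathrm{Imm},\mathrm{Emb})$ with a one-dimensional normal bordism group of double points. This is finitely generated because the target is simply connected. So $\pi_1\mathrm{Emb}$ is polycyclic, and the image of our group is finitely generated. \qed

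\subsection{Proof of Theorem \ref{thm-3}}\label{subsec-spheres}

We work in case (C). The group $\pi_0\Diff_\partial(S^1\times D^3)$ is abelian, since two diffeomorphisms can be isotoped to have disjoint supports. By Proposition \ref{prop-value}, the $\theta_k$ freely generate an abelian subgroup of $\pi_0\Diff(M)$. Its elements are homotopic to the identity, as in the proof of (ii).

Let $\theta$ be a non-trivial element of this group. Suppose that a contact isotopy takes $\hat\theta(\Lambda^+)$ to $\Lambda^+$, and let $\cK$ be its kernel. We will show that $\Theta_\theta(s,2)$ has degree at most $1$ in $s$, which contradicts Proposition \ref{prop-value}. This is a contact counterpart of Watanabe's restriction on the invariants of diffeomorphisms supported in the complement of a fiber \cite{Wa}.

Let $Q$ be the kernel of the functor $\cK_1\circ\theta_*(-)$, and put $q(G)=Q\circ G\circ Q^{-1}$. By \eqref{eq-zeta}, $q\cong\theta_*$ on $\cC$.

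Fix a transcendental $a\in\C$, and take coefficients in the local ring $\cO=\Q[a]_{(a)}\subset\C$. A complex is microsupported in $\Lambda^+$ if and only if its cohomology sheaves are constant on $\Sigma$ and on $M\setminus\Sigma$, and the generization map to a prescribed side of $\Sigma$ is an isomorphism. Such a sheaf is a module with an endomorphism $x$, given by the other generization map. Let $\cF$ correspond to the module $\cO$ with $x=a$. Orient the circle so that $\cF\otimes\C=L_a$. The dual $\cF'=\mathcal{H}om(\cF,\cO_M)$ is a sheaf of the same kind for the other component of $\Lambda_\Sigma$. Put $P=\cF\boxtimes\cF'$.

\begin{lemma}\label{lem-lattice}
$q(P)\cong P$.
\end{lemma}
\begin{proof}
The complex $\cG=Q\circ\cF$ is microsupported in $\Lambda^+$, and $\cG\otimes\C\cong L_a$. Its stalks are perfect. Indeed, $\cK\circ\theta_*\cF$ has perfect microstalks, and perfect stalks at $u=0$. Along a generic path in $M\times[0,1]$, the stalk changes by a microstalk at finitely many points.

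Let $\cF_0$ and $\cG_0=Q\circ\cF_0$ be the reductions modulo $a$, with scalars extended to $\C$. Sheaves on which $x$ has disjoint spectra are orthogonal, so $\cG_0$ splits according to the eigenvalues of $x$. For $b\neq0$, the sheaf $\cF_0$ is orthogonal to $L_b$, and $Q\circ L_b\cong L_b$. Hence $\cG_0$ is orthogonal to all $L_b$, and $x$ is nilpotent on its cohomology sheaves.

There is then a non-zero map from the highest cohomology sheaf of $\cG_0$ to the lowest. If their degrees differed, this would give a non-zero endomorphism of $\cG_0$ of negative degree, and $\cF_0$ has none. So $\cG_0$ lies in one degree, and the stalks of $\cG$ are free modules in that degree. Since $\cG\otimes\C\cong L_a$, we get $\cG\cong\cF$. The same argument gives $\cF'\circ Q^{-1}\cong\cF'$.
\end{proof}

The groups
\[
\Hom^*(P,I)=\Hom^*(\cF,\cF)=\Ext^*_{\cO[x]}(\cO,\cO)\otimes H^*(S^3;\cO)
\]
are free over $\cO$, so they embed in their complexification $H^*(M;\C)$. The cone of the unit $\cO_M\to\mathcal{H}om(\cF,\cF)$ is the sheaf $(\cO/a)_\Sigma$ in degree $1$. Hence
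\begin{equation}\label{eq-pole}
\Hom^0(P,I)=\cO\cdot\epsilon_a,\qquad\Hom^4(P,I)\subset a^{-1}H^4(M;\cO).
\end{equation}

Let $\cE$ be the stable category of pairs consisting of a kernel $G$ over $\cO$ and an isomorphism $G\cong q(G)$. Its morphism complexes are the fibers of $1-q$ on the morphism complexes of kernels. On $\cC$ we have $q\cong\theta_*$. So the natural extensions of $I$, $P_b$ and $T_b$ to the mapping torus of $\theta\times\theta$ make them objects of $\cE$, defined over $\Q$, for $b=1,2,4$.

By Lemma \ref{lem-lattice}, $P$ is also an object of $\cE$. By \eqref{eq-pole}, we may rescale its isomorphism by a unit so that $\epsilon_a$ is preserved. Then $P\otimes\C$ is the natural extension of $P_a$ to the mapping torus. By the description of $T_b$ in Section \ref{subsec-T},
\[
\Hom^*_{\cE}(T_b,T_{b'})\otimes\C=H^*(C_\theta;\cL_{b'/b}),\qquad
\Hom^*_{\cE}(P,T_b)\otimes\C=H^*(C_\theta;\cL_{b/a}).
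\]

Since $a-b$ is a unit, $\Hom^*(P,P_b)=0$. So $\Hom^j_{\cE}(P,T_b)=\Hom^{j-3}_{\cE}(P,I)$. The functor $q$ acts trivially on $\Hom^*(P,I)\subset H^*(M;\C)$. Hence these groups are free, and $\Hom^8_{\cE}(P,T_4)=\Hom^4(P,I)$.

We obtain morphisms of degree $3$ in $\cE$,
\[
P\longrightarrow T_1\longrightarrow T_2\longrightarrow T_4,
\]
which complexify to $\omega_{1/a},\omega_2,\omega_2$. The first comes from $\epsilon_a$, and the other two are defined over $\Q$. Consecutive compositions lie in free modules and vanish over $\C$, so they vanish. The Toda bracket is therefore defined in $\cE$, and its elements complexify to $\pm\Theta_\theta(a^{-1},2)$. By \eqref{eq-pole},
\[
\Theta_\theta(a^{-1},2)\in a^{-1}\cO .
\]
But by Proposition \ref{prop-value}, $\Theta_\theta(s,2)$ is a Laurent polynomial with rational coefficients and of degree at least $3$. This is a contradiction. Applying the result to $\theta'^{-1}\theta$ shows that distinct classes $\theta,\theta'$ give non-isotopic Legendrian spheres.

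It remains to show that $\hat\theta(\Lambda^+)$ is smoothly isotopic to $\Lambda^+$. Use the invariant framing to write $U^*M=M\times S^3$. Then $\Lambda^+=\Sigma\times\{v\}$ for some $v$, and $\hat\theta(\Lambda^+)$ is the graph of the Gauss map of $\theta(\Sigma)$. In the universal cover of $M$, a lift of $\theta(\Sigma)$ and a distant lift of $\Sigma$ cobound a region of Euler characteristic zero. So the Gauss map has degree zero by Hopf's theorem, and $\hat\theta(\Lambda^+)$ is isotopic to $\theta(\Sigma)\times\{v\}$.

Homotopic diffeomorphisms of a closed orientable $4$-manifold with free fundamental group are pseudo-isotopic \cite{KK}. Hence $\theta(\Sigma)\times\{v\}$ is concordant to $\Sigma\times\{v\}$. Concordance implies isotopy in codimension at least three \cite{Hud}, and this completes the proof. \qed

\end{document}
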